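\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\newcommand{\vp}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tM}{\widetilde M}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title{Classification of Anosov endomorphisms of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the theorem of Franks and Newhouse to non-invertible maps. Let $f$ be a $\mathcal C^1$ Anosov endomorphism of a closed manifold $M$, whose stable or unstable spaces are one-dimensional. We prove that $M$ is homeomorphic to an infranilmanifold, and that the natural extension of $f$ is conjugate to that of a hyperbolic affine map. Transitivity is not assumed, and the unstable spaces may depend on prehistories. When the stable spaces are lines, $M$ need not carry an invariant foliation of codimension one. We replace this foliation by a closed current, obtained by averaging a $1$-form over all the inverse branches of the iterates of $f$. As consequences, these maps are topologically mixing, and all Anosov endomorphisms in dimension at most three are classified. Examples show that tori do not suffice as models.
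\end{abstract}

\section{Introduction}\label{sec1}

A central problem of hyperbolic dynamics asks whether a map which is hyperbolic on a whole closed manifold must be algebraic. Two classical theorems give a positive answer. By Franks (\cite{Fr}) and Newhouse (\cite{Ne}), an Anosov diffeomorphism of codimension one is conjugate to a toral automorphism. By Shub (\cite{Sh}), Franks and Gromov (\cite{Gr}), an expanding map is conjugate to an affine map of an infranilmanifold.

Both kinds of maps belong to the class of \textbf{Anosov endomorphisms}, studied by Ma\~n\'e and Pugh (\cite{MP}) and by Przytycki (\cite{Pr}). For this class the classification problem has three parts. Is the manifold an infranilmanifold? Is the map transitive? Is its space of full orbits conjugate to that of an affine map? If the manifold is known in advance to be a torus or an infranilmanifold, the last two questions were treated by Aoki and Hiraide (\cite{AH}) and by Sumi (\cite{Su}), following Franks and Manning (\cite{Ma}). On general manifolds there are criteria for transitivity which assume that the non-wandering set has interior (\cite{CM}).

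Here we answer all three questions in \textbf{codimension one}, with no hypothesis on the manifold or on the non-wandering set. To our recollection, Hiraide announced a classification of this kind in conference notes; we know of no published proof, and we do not use that announcement. The problem in higher codimension is not addressed.

The difficult case is the one in which the stable spaces are lines. The proofs for diffeomorphisms, including the short proof in \cite{Hi}, work with the codimension one unstable foliation of the compact manifold $M$. For an endomorphism this foliation \textbf{need not exist}, since infinitely many unstable manifolds may cross at one point. A lift of the map to the universal cover does have an unstable foliation, but the deck transformations do not preserve it. The conclusion is also different, as the fundamental group can now be nilpotent and not virtually abelian.

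The \textbf{plan of the proof} is as follows.

In Proposition \ref{class} we average a $1$-form over the inverse branches. After division by the number of branches the averages still grow exponentially, while their exterior derivatives are exponentially smaller. This produces a class in the first cohomology which is contracted by the map, and is almost nonnegative along stable leaves. The construction is a version, for non-invertible maps, of the currents of Ruelle and Sullivan (\cite{RS}). Averages over all consecutive preimages, and the comparison between their number and the stable derivative, were used for measures by Mihailescu (\cite{Mi}). When the unstable spaces are lines, we obtain the class in Proposition \ref{planes} from Novikov's theorem, as is usual for diffeomorphisms.

The class gives a \textbf{height function} on the universal cover, through the series used by Franks for semiconjugacies. In Theorem \ref{height} we show that this function is strictly monotone on the one-dimensional leaves. This step plays the role of Newhouse's theorem. We then obtain a global product structure in Proposition \ref{product}, and polynomial growth in Proposition \ref{growth}. The route from polynomial growth to an algebraic model is the one of Brin and Manning (\cite{BM}); it leads to the main result, Theorem \ref{main}. Section \ref{sec3} contains consequences and examples.

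\section{Main results.}\label{sec2}

Our \textbf{general setting} is a closed connected Riemannian manifold $M$ of dimension $m$, and a $\mathcal C^1$ local diffeomorphism $f:M\to M$. The \textit{natural extension} of $f$ is the shift on the compact space of full orbits $(x_n)_{n\in\Z}$, where $f(x_n)=x_{n+1}$.

\begin{defn}\label{anosov}
The map $f$ is an \textbf{Anosov endomorphism} if along every full orbit there is a $Df$-invariant splitting $E^s\oplus E^u$, such that $E^s$ is exponentially contracted and $E^u$ is exponentially expanded, with constants independent of the orbit. It has \textbf{codimension one} if $\min(\dim E^s,\dim E^u)=1$.
\end{defn}

An \textit{infranilmanifold} is a closed manifold $\Gamma\backslash N$. Here $N$ is a simply connected nilpotent Lie group, and $\Gamma\subset N\rtimes\mathrm{Aut}(N)$ is a discrete torsion free subgroup with finite image in $\mathrm{Aut}(N)$. A self-map of $\Gamma\backslash N$ is \textit{affine} if it lifts to $y\mapsto y_0\Psi(y)$ with $\Psi\in\mathrm{Aut}(N)$. It is \textit{hyperbolic} if $D\Psi$ has no eigenvalue of modulus one.

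Let $f$ be an Anosov endomorphism of codimension one. We fix a lift $F$ to the universal cover $\tM$, and denote the deck group by $\Gamma$. Then $F$ is a diffeomorphism, and $\varphi(\gamma):=F\gamma F^{-1}$ is an injective endomorphism of $\Gamma$ whose image has finite index. For a large even integer $k$ we put
$$
G:=F^{k}\ \text{ if }\dim E^s=1\ \text{ (\textbf{Case I})},\qquad G:=F^{-k}\ \text{ otherwise (\textbf{Case II}).}
$$
In the rest of this section, \textit{the words stable and unstable refer to $G$}.

We use the following standard facts (\cite{MP}, \cite{Pr}). The diffeomorphism $G$ has continuous stable and unstable foliations $W^s,W^u$, with complete $\mathcal C^1$ leaves homeomorphic to $\R$ and $\R^{m-1}$ respectively. The group $\Gamma$ preserves $W^s$ in Case I, and $W^u$ in Case II. We write $\dist_s,\dist_u$ for the distances inside the leaves, and $B^s,B^u$ for the corresponding closed balls. There are constants $\nu<1<\Lambda$ such that $G$ contracts $\dist_s$ by the factor $\nu$, $G^{-1}$ contracts $\dist_u$ by the factor $\nu$, and $G^{\pm1}$ are $\Lambda$-Lipschitz.

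The \textit{local product structure} is uniform. Namely there is $\vp>0$ such that for every $x$, the map
$$
(a,b)\mapsto W^u_{loc}(a)\cap W^s_{loc}(b),\qquad (a,b)\in B^s(x,\vp)\times B^u(x,\vp),
$$
is a homeomorphism onto a neighbourhood of $x$, called a \textit{box}. Its stable and unstable slices have leafwise diameter at most $1$. The discs $B^u(x,\vp)$ are uniformly bi-Lipschitz to bounded subsets of $\R^{m-1}$. Also, given $\delta>0$, the leaf $W^s(y)$ meets $B^u(x,\delta)$ whenever $\dist(x,y)$ is small enough in terms of $\delta$; the same holds with $s$ and $u$ interchanged.

We orient $W^s$; since $k$ is even, $G$ preserves this orientation. A \textit{stable arc} $J=[x,y]$ is a nondegenerate compact interval of a stable leaf, with $x$ before $y$. Its length is denoted by $|J|$, and for a function $H$ on $\tM$ we put $H[J]:=H(y)-H(x)$.

\begin{defn}\label{slide}
A \textbf{slide} of a stable arc $J$ is a continuous map $\xi:J\times[0,1]\to\tM$ with $\xi(a,0)=a$, such that each $\xi(\cdot,t)$ is a homeomorphism onto a stable arc, and each $\xi(a,\cdot)$ is a path in an unstable leaf. These paths are the \textit{tracks} of the slide. Their diameters are measured with $\dist_u$.
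\end{defn}

By working in boxes one sees that a slide of $J$ is determined by any one of its tracks, and that the length of $\xi(J,t)$ is continuous in $t$. A priori an arc cannot be slid along every unstable path, because its length could become infinite on the way.

\begin{lem}\label{sliding}
a) For every $K$ there is $\delta(K)>0$ with the following property. If $|J|\le K$ and $z\in J$, then every path in $B^u(z,\delta(K))$ starting at $z$ is a track of a slide of $J$, all of whose tracks have diameter at most $1$.

b) For every $D$ there is $\eta(D)>0$ with the following property. If all the tracks of a slide from $J$ to $J'$ have diameter at most $D$, then $|J'|\le |J|/\eta(D)+1$.
\end{lem}

\begin{proof}
For a), choose $j\ge0$ with $\nu^jK\le\vp$, and let $\delta(K):=\vp\Lambda^{-j}$. The images under $G^j$ of $J$ and of $B^u(z,\delta(K))$ lie in the two axes of the box at $G^jz$. We slide inside this box and apply $G^{-j}$, which contracts the tracks.

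For b), choose $j\ge0$ with $\nu^jD\le\vp$, and let $\eta(D):=\vp\Lambda^{-j}$. Take a subarc $I\subset J$ with $|I|\le\eta(D)$, and a point $z\in I$. The images under $G^{-j}$ of $I$ and of the track of $z$ lie in the two axes of the box at $G^{-j}z$. By uniqueness, the image under $G^{-j}$ of the slide of $I$ is the product slide in this box. So the final position of $I$ has length at most $\nu^j\le1$. It remains to cut $J$ into at most $|J|/\eta(D)+1$ such subarcs.
\end{proof}

In Case I we denote by $\Gamma'\subset\Gamma$ the subgroup, of index at most two, which preserves the orientation of $W^s$. Then $\varphi(\Gamma')\subset\Gamma'$. Thus $G$ induces an Anosov endomorphism $g$ of $M':=\Gamma'\backslash\tM$, whose stable line bundle is oriented.

\begin{pro}\label{class}
In Case I there are $\lambda\in(0,1)$, $C>0$, and a smooth closed non-exact $1$-form $\omega$ on $M'$, whose primitive $\Theta:\tM\to\R$ satisfies
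\begin{equation}\label{theta}
|\Theta\circ G-\lambda\Theta|\le C,\qquad \Theta[J]\ge -C\ \text{ for every stable arc }J.
\end{equation}
\end{pro}

\begin{proof}
Let $\kappa$ be the number of $g$-preimages of a point. For a function or a form $\beta$ on $M'$, define
$$
\cL\beta:=\frac1\kappa\sum_\sigma\sigma^*\beta,
$$
where $\sigma$ runs over the local inverse branches of $g$. Then $\cL^n$ is the average over the $\kappa^n$ inverse branches of $g^n$, and $\cL g^*$ is the identity. Let $X$ be the positive unit vector field tangent to the stable leaves. Choose a smooth $1$-form $\alpha$ with $\alpha(X)\ge1$, and put $\beta_n:=\cL^n\alpha$.

Consider an inverse branch $\sigma$ of $g^n$ at a point, and extend the corresponding piece of orbit to a full orbit. The derivative $D\sigma$ sends $X$ to a positive multiple of $X$, of norm at least $\nu^{-n}$. On the unstable space of this orbit it has norm at most $\nu^n$. The angle between the two spaces is bounded below, and the stable space is a line. Hence, with a uniform constant $C_0$,
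$$
\|D\sigma\|\le C_0|D\sigma(X)|,\qquad \|\wedge^2D\sigma\|\le C_0\nu^n|D\sigma(X)|.
$$
As $\sigma$ is $\mathcal C^1$, we have $d(\sigma^*\alpha)=\sigma^*d\alpha$ in the sense of distributions. By averaging over $\sigma$ we find constants $c,C_1>0$ such that, at every point,
\begin{equation}\label{forms}
\beta_n(X)\ge\nu^{-n},\qquad c|\beta_n|\le\beta_n(X),\qquad |d\beta_n|\le C_1\nu^n\beta_n(X).
\end{equation}

We first construct a closed current which is an eigenvector of $\cL$. Put
$$
b_n:=\int_{M'}\beta_n(X)\,d\mathrm{vol},\qquad \rho:=\limsup_n b_n^{1/n}\in[\nu^{-1},\Lambda],\qquad a_n:=\rho^{-n}b_n.
$$
We claim that there is a sequence of pairs $n<n'$ along which
\begin{equation}\label{folner}
\frac1A\Big(a_n+a_{n'}+\sum_{n\le j<n'}\nu^ja_j\Big)\to0,\qquad\text{where }A:=\sum_{n\le j<n'}a_j.
\end{equation}
Suppose that $\sum a_j=\infty$, and take $n=0$. Since $\limsup a_j^{1/j}=1$, the series $\sum\nu^ja_j$ converges and $A$ grows subexponentially in $n'$. So $a_{n'}/A$ cannot stay bounded away from zero, and (\ref{folner}) follows. Suppose next that $\sum a_j<\infty$. The tails of this series do not decay exponentially, so $a_n/\sum_{j\ge n}a_j\to0$ along some sequence $n\to\infty$. It is then enough to take $n'$ sufficiently large in terms of $n$.

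Consider the forms $\tau:=A^{-1}\sum_{n\le j<n'}\rho^{-j}\beta_j$. They satisfy $\int\tau(X)\,d\mathrm{vol}=1$, and they are bounded in $L^1$ by (\ref{forms}). By (\ref{forms}) and (\ref{folner}), both $d\tau$ and $\cL\tau-\rho\tau$ tend to zero in $L^1$. Let $T$ be a weak limit; it is a $1$-form whose coefficients are measures. Pull-back by a $\mathcal C^1$ diffeomorphism is weakly continuous on such forms. Therefore
$$
T\ne0,\qquad dT=0,\qquad \cL T=\rho T.
$$
Moreover $T(Y)$ is a nonnegative measure for every continuous local vector field $Y$ with $|Y-X|\le c$. By de Rham's theorem, $T=\omega+du$, where $\omega$ is smooth and closed. The distribution $u$ belongs to $L^1$, since its derivatives are measures.

Next we show that $u$ is bounded. Let $\Theta$ be a primitive of $\omega$ on $\tM$, and let $U$ be the sum of $\Theta$ and the lift of $u$. In a small convex chart there is an open convex cone $Q$ of constant vectors, containing all the values of $X$ in the chart, such that $\partial_vU\ge0$ for all $v\in Q$. By mollification, $U(y)\ge U(x)$ for any two Lebesgue points with $y-x\in Q$. So for arbitrary $x,y$ in the chart with $y-x\in Q$, and for all small $r$,
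$$
\operatorname*{ess\,sup}_{B(x,r)}U\le\operatorname*{ess\,inf}_{B(y,r)}U .
$$
Every point of the chart can play the role of $x$, and also that of $y$. Thus $U$ is locally essentially bounded, and $u\in L^\infty(M')$.

The chord of a short stable arc belongs to $Q$. Hence the function
$$
U^*(x):=\lim_{r\to0}\operatorname*{ess\,sup}_{B(x,r)}U
$$
is nondecreasing along stable leaves. As $|U^*-\Theta|\le\|u\|_\infty$, we obtain $\Theta[J]\ge-2\|u\|_\infty$ for every stable arc $J$.

If $\omega$ were exact, we would have $T=dv$ with $v$ bounded and not almost everywhere constant. Then $\cL v-\rho v$ would be constant. This is impossible, since $\rho>1$ and averaging does not increase the essential oscillation of a function. So $[\omega]\ne0$ in $H^1(M';\R)$, and $\cL[\omega]=\rho[\omega]$.

On this finite-dimensional space $\cL g^*$ is the identity, hence $g^*[\omega]=\lambda[\omega]$ with $\lambda:=1/\rho$. It follows that $\Theta\circ G-\lambda\Theta$ is $\Gamma'$-invariant, and therefore bounded.
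\end{proof}

In the other case the codimension one foliation descends to $M$, and we get a stronger estimate.

\begin{pro}\label{planes}
In Case II the group $\Gamma$ is abelian. There are $\lambda\in(0,1)$, constants $c,C>0$ and a Lipschitz function $\Theta:\tM\to\R$ such that $|\Theta\circ G-\lambda\Theta|\le C$, and
\begin{equation}\label{linear}
\Theta[J]\ge c|J|-C\quad\text{for every stable arc }J.
\end{equation}
\end{pro}

\begin{proof}
If $\gamma x\in W^u(x)$, then the distance from $G^{-n}x$ to $\varphi^{kn}(\gamma)G^{-n}x$ tends to zero. So $\varphi^{kn}(\gamma)=1$ for large $n$, and $\gamma=1$. Thus $\Gamma$ acts freely on the set of leaves of $W^u$. The induced foliation of $M$ has simply connected leaves, and so it has no holonomy.

Novikov's theorem, in its $\mathcal C^0$ form (\cite{HH}, Chapter VIII), says that a codimension one foliation without holonomy of a closed manifold lifts to a foliation of the universal cover with leaf space $\R$. Let $\ell:\tM\to\R$ be the projection to this leaf space. It is locally injective on stable leaves, and we choose it to be increasing on them.

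By H\"older's theorem on free actions on the line, $\Gamma$ is abelian. Moreover there is an injective homomorphism $\theta:\Gamma\to\R$, unique up to a positive factor, such that $\theta(\gamma)>0$ exactly when $\gamma$ moves the points of the leaf space to the right. As $G$ acts increasingly on the leaf space, $\theta\circ\varphi^k=\rho\theta$ for some $\rho>0$. Choose a smooth function $\Theta$ with $\Theta\circ\gamma=\Theta+\theta(\gamma)$ for all $\gamma$. Then $\Theta$ is Lipschitz, and $\Theta\circ G^{-1}-\rho\Theta$ is bounded.

Let $L$ be large, and consider a stable arc $[x,y]$ of length $L$. Mark points on it at successive distances $3$, staying at distance at least $2$ from its ends. By compactness, two marked points have very close projections in $M$. By the local product structure, there are then a subarc $[x',y']$ and $\gamma\in\Gamma$ with $y'\in W^u(\gamma x')$. We have $\theta(\gamma)>0$ and $\dist(x',\gamma x')\le L+1$. Since $\Gamma$ is abelian and acts cocompactly, only finitely many of its elements move some point by at most $L+1$. Among these let $\gamma_0$ have the least positive value of $\theta$. It follows that $\ell(y)\ge\gamma_0\ell(x)$.

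Choose a compact set $Q$ with $\Gamma Q=\tM$, and choose $t_0,j_0$ with $\ell(Q)\subset[t_0,\gamma_0^{j_0}t_0]$. If a stable arc $[x,y]$ has length at least $jL$, and $x\in\gamma Q$, $y\in\gamma'Q$, then
$$
\gamma_0^j\gamma t_0\le\gamma_0^j\ell(x)\le\ell(y)\le\gamma'\gamma_0^{j_0}t_0 .
$$
So $\theta(\gamma')-\theta(\gamma)\ge(j-j_0)\theta(\gamma_0)$, which proves (\ref{linear}).

In particular $\Theta[G^{-n}J]$ grows exponentially with $n$. If $\rho\le1$ it would grow at most linearly. Hence $\rho>1$, and we take $\lambda:=1/\rho$.
\end{proof}

In both cases $\Theta$ is Lipschitz and unbounded, and satisfies (\ref{theta}). We define the \textbf{height function} by
\begin{equation}\label{H}
H:=\lim_{n\to\infty}\lambda^n\,\Theta\circ G^{-n}=\Theta-\sum_{j\ge1}\lambda^{j-1}(\Theta\circ G-\lambda\Theta)\circ G^{-j}.
\end{equation}
The series converges uniformly. So $H$ is uniformly continuous, and $C_H:=\sup|H-\Theta|$ is finite; in particular $H$ is not constant. The first expression in (\ref{H}) shows that $H\circ G=\lambda H$ and that $H$ is constant on unstable leaves. Together with (\ref{theta}), it also shows that $H$ is nondecreasing on stable leaves.

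In Case I we must rule out stable arcs on which $H$ is constant. Let $\psi_t$ be the unit speed flow along the stable leaves of $M'$. Denote by $R$ the union of those minimal sets of $\psi$ on which the integrals of $\omega$ over orbit segments are bounded, and by $\widetilde R$ its full preimage in $\tM$. These sets may be empty. Notice that $\widetilde R$ is $\Gamma'$-invariant, although $H$ need not be equivariant.

\begin{lem}\label{trapped}
In Case I the following hold.

a) The function $H$ is constant on every stable leaf contained in $\widetilde R$.

b) There is $K>0$ such that every stable arc $J$ with $|J|\ge K$ and $H[J]\le1$ contains a point $z$ for which $B^u(z,1)$ meets $\widetilde R$.
\end{lem}

\begin{proof}
a) Let $Y\subset R$ be one of the minimal sets above. We first check that all the points of $g^{-n}Y$ are recurrent for $\psi$. The map $g^n:g^{-n}Y\to Y$ is a finite covering, and orbits lift to orbits. If $Y'\subset g^{-n}Y$ is closed and invariant, then the number of its points above $y\in Y$ is upper semicontinuous in $y$ and constant along orbits. This number is therefore constant on $Y$, and so $Y'$ is open in $g^{-n}Y$. Removing minimal subsets one at a time, we see that $g^{-n}Y$ is a finite union of minimal sets. This proves the recurrence.

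Now let $W$ be a stable leaf above $Y$. Then $\Theta$ is bounded on $W$. Hence $H$ is bounded on $W$, and on each of the leaves $G^{-n}W$. Suppose that $H[J]>0$ for some $J\subset W$, and fix $n$ with $\lambda^{-n}H[J]>4C_H+2$. Then $\Theta[G^{-n}J]>2C_H+2$. By recurrence, $G^{-n}W$ contains infinitely many disjoint arcs $I$ with $\Theta[I]>2C_H+1$, and thus with $H[I]>1$. This is impossible for a bounded nondecreasing function.

b) As $\widetilde R$ is a union of stable leaves, it is enough to show that for each $\delta>0$, all sufficiently long arcs with $H[J]\le1$ come within distance $\delta$ of $\widetilde R$. Suppose not, and take counterexamples whose lengths tend to infinity. The oscillation of $\Theta$ on each of them is at most $2C_H+1$. Let $x\in M'$ be a limit of the projections of their midpoints. The closure of the $\psi$-orbit of $x$ is at distance at least $\delta$ from $R$. The integrals of $\omega$ over orbit segments in this closure are bounded by $2C_H+1$. So any minimal subset of this closure lies in $R$, a contradiction.
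\end{proof}

We come now to the key step of the proof.

\begin{thm}\label{height}
The function $H$ is strictly increasing on every stable leaf. Moreover there is $K>0$ such that $H[J]>1$ whenever $|J|\ge K$.
\end{thm}

\begin{proof}
In Case II the second assertion follows from (\ref{linear}). It implies the first one, since $H[J]=\lambda^nH[G^{-n}J]$. Consider then Case I, and take $K$ from Lemma \ref{trapped}.

Let $S$ be the set of points which have no neighbourhood on which $H$ is constant. It is closed, nonempty and $G$-invariant. In a box, $H$ depends only on the stable coordinate. Hence $S$ is a union of unstable leaves, and $x\notin S$ if and only if $H$ is constant near $x$ in $W^s(x)$. By Lemma \ref{trapped}, the set $S$ does not meet $\widetilde R$, nor $G\widetilde R$.

Call a stable arc \textit{flat} if $H$ is constant on it and at least one of its endpoints belongs to $S$. This property is preserved by $G^{\pm1}$ and by slides. We claim that there are no flat arcs.

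Suppose that there is one. By iterating it backwards and passing to a subarc, we get a flat arc $J_0$ of length exactly $K$. We construct inductively flat arcs $J_n$ of length $K$, together with slides from $GJ_n$ to $J_{n+1}$ whose tracks have diameter at most
$$
D_1:=\lceil\Lambda/\delta(K)\rceil .
$$
Given $J_n$, Lemma \ref{trapped} provides an unstable path of length at most $1$ from a point of $J_n$ to $\widetilde R$. Its image under $G$ has length at most $\Lambda$, and joins $GJ_n$ to $G\widetilde R$. Cut this image into at most $D_1$ pieces of length at most $\delta(K)$. The arc $GJ_n$ is shorter than $K$. Using Lemma \ref{sliding} a), we slide it along these pieces in succession, and we stop at the first moment when its length equals $K$. Such a moment must occur. Otherwise the slide would end in a flat arc contained in $G\widetilde R$, whereas $G\widetilde R\cap S=\emptyset$. The arc obtained at that moment is $J_{n+1}$. Each piece contributes at most $1$ to the diameter of a track, so the construction is complete.

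Applying $G^{-n-1}$, we get a slide from $G^{-n}J_n$ to $G^{-n-1}J_{n+1}$ whose tracks have diameter at most $\nu^{n+1}D_1$. By concatenation, for every $n$ there is a slide from $J_0$ to $G^{-n}J_n$ whose tracks have diameter at most $D:=D_1/(1-\nu)$. Lemma \ref{sliding} b) now gives
$$
\nu^{-n}K\le|G^{-n}J_n|\le K/\eta(D)+1\qquad\text{for all }n.
$$
This contradiction proves the claim.

If a stable leaf met both $S$ and its complement, then the closure of a complementary interval would contain a flat arc. So $S$ is a union of stable leaves, as well as of unstable leaves. It is therefore open, and $S=\tM$ by connectedness. Thus $H$ is constant on no stable arc, and so it is strictly increasing. Finally $\widetilde R=\emptyset$, and the second assertion follows from Lemma \ref{trapped} b).
\end{proof}

From now on the two cases are treated together. By Theorem \ref{height} and the uniform continuity of $H$, there is $C_2>0$ such that
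\begin{equation}\label{coarse}
|J|\le K(H[J]+1),\qquad |H(x)-H(y)|\le C_2(\dist(x,y)+1).
\end{equation}
In particular $H$ maps every stable leaf homeomorphically onto $\R$. We denote by $P_t(x)$ the point of $W^s(x)$ at which $H=t$. It depends continuously on $(t,x)$, and $G\circ P_t=P_{\lambda t}\circ G$.

\begin{pro}\label{product}
The level sets of $H$ are the unstable leaves, and $\tM$ is homeomorphic to $\R^m$. Moreover:

a) For all $r,\delta>0$ there is $j$ such that, if $\dist(F^nx,F^ny)\le r$ for all $|n|\le j$, then $\dist(x,y)\le\delta$.

b) For every $r$ there is $r'$ such that, if $\dist(Fx_n,x_{n+1})\le r$ for all $n\in\Z$, then some point $z$ satisfies $\dist(F^nz,x_n)\le r'$ for all $n\in\Z$.
\end{pro}

\begin{proof}
The set $H^{-1}(t)=P_t(\tM)$ is connected. It meets each box in at most one unstable slice. So it is a single unstable leaf, and its two topologies agree. The map $(H,P_0)$ is then a homeomorphism from $\tM$ onto $\R\times H^{-1}(0)\cong\R^m$.

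We need an estimate for the projections: for every $a>0$ there is $\delta_a>0$ such that
\begin{equation}\label{proj}
|H(x)-t|\le a,\quad \dist(x,y)\le\delta_a\quad\Longrightarrow\quad\dist_u(P_tx,P_ty)\le1 .
\end{equation}
Indeed the stable segment between $x$ and $P_tx$ has length at most $K':=K(a+1)$. If $\delta_a$ is small, then $W^s(y)$ meets $B^u(x,\delta(K'))$, and we apply Lemma \ref{sliding} a).

Write $\langle x,y\rangle:=P_{H(y)}x$ for the unique point of $W^s(x)\cap W^u(y)$. By (\ref{coarse}), and by (\ref{proj}) applied along a geodesic from $x$ to $y$, for every $r$ there is $B(r)$ such that
\begin{equation}\label{bracket}
\dist(x,y)\le r\quad\Longrightarrow\quad\dist_s(x,\langle x,y\rangle)\le B(r),\quad \dist_u(\langle x,y\rangle,y)\le B(r).
\end{equation}

As $F^{\pm1}$ are Lipschitz, it suffices to prove a) and b) for $G$. For a), we use (\ref{bracket}) at time $-j$ for the stable distance, and at time $j$ for the unstable one. This gives $\dist(x,y)\le2\nu^jB(r)$.

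For b), suppose that $\dist(Gx_n,x_{n+1})\le r$. All the bounds below depend only on $r$. The numbers $H(x_{n+1})-\lambda H(x_n)$ are bounded. So the limit $t:=\lim_{n\to-\infty}\lambda^{-n}H(x_n)$ exists, and $H(x_n)-\lambda^nt$ is bounded for $n\in\Z$. By (\ref{coarse}), the point $y_n:=P_{\lambda^nt}(x_n)$ is at bounded distance from $x_n$. The points $Gy_n$ and $y_{n+1}$ belong to the same unstable leaf, and $\dist_u(Gy_n,y_{n+1})$ is bounded by (\ref{bracket}). Hence $G^{-n}y_n$ converges in the leaf $H^{-1}(t)$ to a point $z$, as $n\to+\infty$. By summing a geometric series, $\dist_u(G^nz,y_n)$ is bounded for all $n\in\Z$.
\end{proof}

\begin{pro}\label{growth}
The group $\Gamma$ has polynomial growth.
\end{pro}

\begin{proof}
Fix $o\in H^{-1}(0)$. It is enough to cover the ball $B(o,r)$, for $r\ge2$, by $r^{O(1)}$ sets of bounded diameter.

On this ball $|H|\le2C_2r$. Choose $n=O(\log r)$ with $2C_2r\lambda^n\le1$. Every point of $G^nB(o,r)$ is joined to $G^no$ by a path of length at most $\Lambda^nr$, along which $|H|\le1$. By (\ref{proj}), the set $P_0G^nB(o,r)$ lies in an unstable ball of radius $r_1:=\Lambda^nr/\delta_1+1=r^{O(1)}$.

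Such an unstable ball is covered by $r^{O(1)}$ sets of leafwise diameter at most $\delta(2K)$. To see this, apply $G^{-j}$, where $j=O(\log r)$ and $\nu^jr_1\le\vp$. Cover the resulting subset of a local unstable disc by $O(\Lambda^{j(m-1)})$ sets of diameter at most $\Lambda^{-j}\delta(2K)$, and apply $G^j$.

Now suppose that $x,x'\in B(o,r)$ satisfy
$$
|H(x)-H(x')|\le1,\qquad \dist_u(P_0G^nx,P_0G^nx')\le\delta(2K).
$$
The stable segment between $P_0G^nx$ and $G^nx$ has length at most $2K$. By Lemma \ref{sliding} a), there is $w\in W^s(G^nx')$ with $\dist_u(G^nx,w)\le1$. The point $G^{-n}w$ is within distance $1$ of $x$, it lies on $W^s(x')$, and its height is $H(x)$. So $\dist(x,x')\le1+2K$ by (\ref{coarse}). Since $H(B(o,r))$ is covered by $O(r)$ unit intervals, we obtain the required covering.
\end{proof}

We can now prove the classification.

\begin{thm}\label{main}
Let $f$ be a $\mathcal C^1$ Anosov endomorphism of codimension one of a closed connected manifold $M$. Then there are an infranilmanifold $M_0$ and a hyperbolic affine map $f_0:M_0\to M_0$ such that:

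i) $M$ is homeomorphic to $M_0$, and $M_0$ is a torus if $\dim E^u=1<\dim E^s$;

ii) suitable lifts of $f$ and $f_0$ to the universal covers are topologically conjugate;

iii) the natural extensions of $f$ and $f_0$ are topologically conjugate.
\end{thm}

\begin{proof}
By Proposition \ref{product} the manifold $M$ is aspherical, so $\Gamma$ is torsion free. By Proposition \ref{growth} and Gromov's theorem (\cite{Gr}), $\Gamma$ is virtually nilpotent.

Every finitely generated, torsion free, virtually nilpotent group is the fundamental group of an infranilmanifold, and every isomorphism between two such fundamental groups is induced by an affine map (\cite{LR}, \cite{De}). We apply this to $\Gamma$ and to $\varphi:\Gamma\to\varphi(\Gamma)$. We obtain $M_0=\Gamma\backslash N$, and an affine map $\Phi(y)=y_0\Psi(y)$ of $N$ with $\Phi\gamma=\varphi(\gamma)\Phi$. It induces a map $f_0$ of $M_0$.

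The manifolds $M$ and $M_0$ are homotopy equivalent, and in particular $\dim N=m$. A closed manifold which is homotopy equivalent to an infranilmanifold is homeomorphic to it. This is proved in \cite{FH} for $m\ge5$ and in \cite{FQ} for $m=4$; it follows from geometrization for $m=3$ (see \cite{Lu}), and it is classical for $m=2$. Together with Proposition \ref{planes}, this gives i).

Give $N$ a left invariant metric for which $\Gamma$ acts by isometries. A homotopy equivalence lifts to a continuous $\Gamma$-equivariant quasi-isometry $q:N\to\tM$. The function $\dist(Fq(y),q\Phi(y))$ is $\Gamma$-invariant, hence bounded. By Proposition \ref{product} there is a constant $C_3$, and for every $y\in N$ a unique point $h(y)$, such that
\begin{equation}\label{shadow}
\dist(F^nh(y),q\Phi^n(y))\le C_3,\qquad n\in\Z.
\end{equation}
Then $h\Phi=Fh$. The map $h$ is continuous by Proposition \ref{product} a), and it is proper because it is at bounded distance from $q$. Also $h(y)=h(y')$ if and only if the $\Phi$-orbits of $y$ and $y'$ stay at bounded distance. By left invariance, this means that the sequence $D\Psi^n\log(y^{-1}y')$, $n\in\Z$, is bounded.

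If $D\Psi$ had an eigenvalue of modulus one, some $v\ne0$ would have a bounded orbit under $D\Psi$. Then $h$ would be constant on the unbounded set $\exp(\R v)$, contradicting properness. So $f_0$ is hyperbolic, and consequently $h$ is injective. By invariance of domain, the proper injective map $h$ is a homeomorphism onto $\tM$. This proves ii).

For iii), a \textit{lift} of a full orbit of $f$ will mean a sequence $(x_n,\gamma_n)\in\tM\times\Gamma$, where the points $x_n$ project to the orbit and $Fx_n=\gamma_nx_{n+1}$. Any other lift of the same orbit has the form
\begin{equation}\label{gauge}
\big(\zeta_nx_n,\ \varphi(\zeta_n)\gamma_n\zeta_{n+1}^{-1}\big),\qquad\zeta_n\in\Gamma .
\end{equation}
The same definitions apply to $f_0$. We say that a full orbit of $f$ and a full orbit of $f_0$ are \textit{partners} if they have lifts $(x_n,\gamma_n)$ and $(y_n,\gamma_n)$, with the same elements $\gamma_n$, such that $\dist(x_n,q(y_n))\le C_3$ for all $n$. This condition is unchanged if (\ref{gauge}) is applied to both lifts.

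For any $j$ we can use (\ref{gauge}) to arrange that $\gamma_n=1$ for all $n\ge-j$. On this half-line the lifts are then true orbits of $F$ or of $\Phi$. By (\ref{shadow}), the maps $h$ and $h^{-1}$ provide partners on the half-line. We undo (\ref{gauge}), let $j\to\infty$ and take a diagonal subsequence. In this way every full orbit of either map gets a partner.

The partner is unique. Indeed two partners of one orbit have lifts with the same $\gamma_n$, which stay at bounded distance. We use the same normalization with $j\to\infty$, and apply Proposition \ref{product} a) for $F$, or the hyperbolicity of $D\Psi$ for $\Phi$.

Finally the relation of being partners is closed. For we may choose all the $x_n$ in a fixed compact set; then the $\gamma_n$ lie in a finite set and the $y_n$ in a compact set, and we can pass to limits. So this relation is the graph of a homeomorphism between the two natural extensions. It clearly commutes with the shifts.
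\end{proof}

\section{Applications. Examples.}\label{sec3}

We first record the non-invertible form of Newhouse's theorem.

\begin{cor}\label{mixing}
Every Anosov endomorphism of codimension one of a closed connected manifold is topologically mixing.
\end{cor}

\begin{proof}
The affine covering $f_0$ has constant Jacobian, so it preserves the volume. Hence its natural extension has an invariant probability measure of full support. By Theorem \ref{main} the same is true for the natural extension of $f$, and so every point of $M$ is non-wandering. The spectral decomposition (\cite{Pr}, \cite{AH}) divides the non-wandering set into finitely many disjoint compact sets, on each of which an iterate of $f$ is mixing. As $M$ is connected there is only one such set.
\end{proof}

\begin{cor}\label{three}
Let $f$ be an Anosov endomorphism of a closed connected manifold $M$ of dimension at most three. Then $M$ is homeomorphic to an infranilmanifold, $f$ is mixing, and its natural extension is conjugate to that of a hyperbolic affine map.
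\end{cor}

\begin{proof}
Since $f$ is onto, $E^u\ne0$. So $f$ is either expanding or of codimension one. We apply the classification of expanding maps (\cite{Sh}, \cite{Gr}) in the first case, and Theorem \ref{main} with Corollary \ref{mixing} in the second.
\end{proof}

Transitivity is a standing hypothesis in much of the ergodic theory of Anosov endomorphisms, and in codimension one it can now be dropped. For instance, let $f$ be of class $\mathcal C^2$ and $\kappa$-to-one. By Corollary \ref{mixing}, $M$ is a connected hyperbolic repellor in the sense of \cite{Mi}. Theorem 2 of that paper then says that for every continuous function $\phi$, the averages
$$
z\mapsto\frac1{n\kappa^n}\sum_{f^ny=z}\ \sum_{i=1}^n\phi(f^iy)
$$
converge in $L^1(M)$ to $\int\phi\,d\mu^-$. Here $\mu^-$ is the equilibrium measure of the potential $\log|\det Df|_{E^s}|$.

\medskip
\textbf{Examples:}

\textbf{1. Nilmanifolds are needed.} Let $N=\R^2\times\R$ be the Heisenberg group, with product $(v,z)(v',z')=(v+v',z+z'+\det(v,v'))$, and let $\Gamma=\Z^2\times\Z$. Put
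$$
\Psi(v,z)=(Av,2z),\qquad A=\begin{pmatrix}3&1\\1&1\end{pmatrix}.
$$
Since $\det A=2$, this is an automorphism of $N$ which maps $\Gamma$ into itself. Its eigenvalues are $2-\sqrt2$, $2+\sqrt2$ and $2$. So it induces a $4$-to-$1$ Anosov endomorphism with one-dimensional stable spaces, on a manifold which is not covered by a torus.

\textbf{2. Natural extensions are needed.} A linear hyperbolic toral endomorphism which is neither invertible nor expanding has arbitrarily small perturbations whose unstable manifolds depend on prehistories (\cite{Pr}; see also \cite{MP}). These perturbations are not conjugate to affine maps. So in Theorem \ref{main} one cannot ask for a conjugacy between $f$ and $f_0$ themselves.

\textbf{3. Self-coverings which cannot be made hyperbolic.} Let $\Sigma$ be a closed surface of genus at least two. The manifold $\Sigma\times S^1$ has self-coverings of every positive degree. Its fundamental group is not virtually nilpotent, so by Corollary \ref{three} it carries no Anosov endomorphism, transitive or not.

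\textbf{4. The contraction cannot be dropped.} Let $M$ be the mapping torus of a hyperbolic automorphism of $\mathbb T^2$, and let $f$ be multiplication by $2$ in each fiber. Then $f$ is a local diffeomorphism which expands an invariant bundle of codimension one, and is isometric on an invariant complementary line bundle. However $\pi_1(M)$ has exponential growth. Thus Proposition \ref{growth} fails if the one-dimensional bundle is only assumed to be dominated.

\end{document}
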